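\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Linear independence of zeros in the hyperelliptic ensemble]{Linear independence of zeros of quadratic Dirichlet $L$-functions in the hyperelliptic ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a positive proportion of the zeros of a typical quadratic Dirichlet $L$-function over $\F_q[x]$ are linearly independent over $\Q$. Here $q$ is any fixed odd prime power and the genus $g$ tends to infinity. The Linear Independence hypothesis says that the zeros span a space of dimension $g$ modulo $\Q$. We prove that the dimension is at least $(\frac13+o(1))g$ on average over the hyperelliptic ensemble, and at least $(1-\varepsilon)g$ for a positive proportion of the ensemble. The proportion $\frac13$ persists when the zeros of up to $\exp(g^{1/2-\varepsilon})$ random $L$-functions are taken together. For prime conductors, along suitable degrees, we obtain $100\%$. The proof uses a factorisation of the $L$-function modulo $4$ and the action of wild inertia at $2$ on its zeros.
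\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rational linear relations between zeros of quadratic Dirichlet $L$-functions in function fields. We keep the constant field fixed, and bound the number of linearly independent zeros from below by a quantity of the conjectured order of magnitude.

The Linear Independence hypothesis (LI), also called the Grand Simplicity Hypothesis, asserts that the non-negative ordinates of the zeros of primitive Dirichlet $L$-functions are linearly independent over $\Q$. It goes back to Ingham's work on the Mertens conjecture \cite{ingham}, and underlies the theory of Chebyshev's bias developed by Rubinstein and Sarnak \cite{RS}. Its first two consequences are that no $L$-function vanishes at the central point and that all zeros are simple. Beyond these two questions very little is known: no ordinate of a zero of $\zeta(s)$ has been proved irrational.

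Let $q$ be odd and let $\cH_{2g+1}$ be the set of monic, square-free $D\in\F_q[x]$ of degree $2g+1$. The zeros of $L(s,\chi_D)$ are described by $g$ pairs of angles $\pm\theta_{j,D}\in\mathbb{R}/\Z$, defined in \eqref{zeros}. In this setting LI is the statement that $1,\theta_{1,D},\dots,\theta_{g,D}$ are linearly independent over $\Q$. It was used by Cha \cite{cha} for prime number races and by Humphries \cite{humphries} for the Mertens conjecture. It can fail, and Li \cite{li} showed that even $L(\frac12,\chi_D)$ can vanish for infinitely many $D$. Still, one expects LI to hold for almost all $D$.

When $g$ is fixed and $q\to\infty$, such statements follow from big monodromy. Building on the work of Chavdarov \cite{chavdarov}, Kowalski \cite{kowalski} proved that in certain one-parameter families of hyperelliptic curves LI fails for a proportion $O_g(q^{-1/\gamma}\log q)$ of the members, where $\gamma=4g^2+2g+4$. He also treated $r$ curves simultaneously for $r=o(\sqrt{\log q})$. See \cite{BDKL} for further developments. These bounds give nothing when $q$ is fixed and $g\to\infty$, which is the limit that corresponds to the problem over $\Q$.

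For fixed $q$, the known results concern the two consequences of LI mentioned above. From the $1$-level density and the pair correlation, Bui and Florea \cite{BF} deduced that $L(\frac12,\chi_D)\neq0$ for at least $94.27\%$ of $D\in\cH_{2g+1}$, and that on average at least $67.25\%$ of the zeros are simple. Ellenberg, Li and Shusterman \cite{ELS} obtained a proportion of non-vanishing that tends to $1$ with $q$, and for large $q$ the statistics of the zeros are now accessible in much wider ranges \cite{wang}. Very recently Koymans, Pagano and Shusterman \cite{KPS} proved $100\%$ non-vanishing for $q\equiv1\pmod 8$ by a $2$-adic method; see also \cite{global}.

To measure progress towards LI itself, let
\[
\delta(D)=\dim_\Q\big(\Q+\Q\theta_{1,D}+\dots+\Q\theta_{g,D}\big)-1 .
\]
This is the largest number of zeros which, together with $1$, are linearly independent over $\Q$. So $0\le\delta(D)\le g$, and LI says that $\delta(D)=g$. It is also the \emph{angle rank} of the Jacobian of $y^2=D(x)$, an invariant studied in connection with the Tate conjecture \cite{DKZ}. Limit laws for the zeros cannot bound $\delta(D)$ from below, because an arbitrarily small perturbation makes all the angles rational. We know of no earlier lower bound of order $g$ for the typical or average value of $\delta(D)$, for any fixed odd $q$. We shall prove that
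\[
\frac{1}{|\cH_{2g+1}|}\sum_{D\in\cH_{2g+1}}\delta(D)\ge\Big(\frac13+o(1)\Big)g
\]
for every odd $q$.

Our argument is also $2$-adic, but it is independent of \cite{KPS} and uses only the $L$-function modulo $4$. The prime factors of $D$ of even degree produce $2$-adic clusters of zeros, and each cluster generates a wildly ramified extension. We compute an invariant of this extension in terms of the symbols $\chi_P(x^{q^i}-x)$, and show with the Weil bound that different clusters almost always have different invariants. The clusters then carry non-isomorphic irreducible representations of the inertia group. This excludes relations among the differences of zeros within the clusters, whatever the length of the relation and the size of its coefficients. The idea of treating the relations as a Galois module is due to Girstmair \cite{girstmair}. It was applied to zeros of $L$-functions, with the global Galois group, by Kowalski \cite{kowalski}.

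The results are stated in Section \ref{results}, and Section \ref{prelim} collects background and some lemmas. In Section \ref{modfour} we compute the $L$-function modulo $4$ and study the clusters. The theorems are proved in Section \ref{rank} and the corollaries in Sections \ref{cors} and \ref{points}.

\section{Statement of results}\label{results}

Throughout, $q$ is an odd prime power, and all implied constants are independent of $q$. The letters $P$ and $Q$ denote monic irreducible polynomials in $\F_q[x]$, and $\cP_d$ is the set of those of degree $d$. We write $d(f)$ for the degree of $f$ and put $|f|=q^{d(f)}$. The set of monic, square-free polynomials of degree $n$ is $\cH_n$, and $\langle F\rangle_{\cH_n}$ is the mean value of $F$ on it. We allow both $n=2g+1$ and $n=2g+2$.

Let $m(d)$ be the largest odd divisor of the integer $d$, and define
\[
\Delta(D)=\frac12\sum_{P|D}\Big(d(P)-m\big(d(P)\big)\Big).
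\]
Our main theorem says that, up to a very small error, $L(s,\chi_D)$ has at least $\Delta(D)$ linearly independent zeros.

\begin{theorem}\label{main}
For every $\varepsilon>0$ we have
\[
\Big\langle\max\big\{\Delta(D)-\delta(D),\,0\big\}\Big\rangle_{\cH_n}\ll_\varepsilon g^{\varepsilon}.
\]
\end{theorem}

Since $\Delta(D)$ depends only on the degrees of the prime factors of $D$, it is easy to average.

\begin{corollary}\label{third}
For every $\varepsilon>0$ we have
\[
\big\langle\delta(D)\big\rangle_{\cH_n}\ge\frac g3+O_\varepsilon(g^\varepsilon).
\]
\end{corollary}

\begin{corollary}\label{distribution}
Fix $0<\varepsilon<\frac12$. As $g\to\infty$, the proportion of $D\in\cH_n$ with $\delta(D)<\varepsilon g$ is at most $C/\log(1/\varepsilon)+o(1)$, and the proportion with $\delta(D)\ge(1-\varepsilon)g$ is at least $c\varepsilon^2+o(1)$. Here $c,C>0$ are absolute constants.
\end{corollary}

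In particular, if $\psi(g)\to\infty$ arbitrarily slowly, then $\delta(D)\ge g/\psi(g)$ for $100\%$ of $D\in\cH_n$.

\begin{remark}
We do not prove that LI holds for almost all $D$, nor that $\delta(D)\sim g$ for almost all $D$. Nearly all of the zeros that come from prime factors of odd degree lie in unramified extensions of $\Q_2$, and our method says nothing about them. It also loses one zero from each cluster. These two losses account for the constant $\frac13$.
\end{remark}

The Grand Simplicity Hypothesis also forbids relations between zeros of different $L$-functions. Let $\delta(D_1,\dots,D_r)$ be the dimension of the subspace of $\mathbb{R}/\Q$ spanned by all the $\theta_{j,D_i}$. It is at most $rg$.

\begin{theorem}\label{joint}
Fix $0<\varepsilon<\frac12$. Uniformly for $1\le r\le\exp(g^{1/2-\varepsilon})$, we have
\[
\frac1{|\cH_n|^r}\sum_{D_1,\dots,D_r\in\cH_n}\delta(D_1,\dots,D_r)\ge\Big(\frac13+o(1)\Big)rg
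\]
as $g\to\infty$.
\end{theorem}

We next consider prime conductors. For $m$ odd, $\ord_m(2)$ denotes the multiplicative order of $2$ modulo $m$.

\begin{theorem}\label{primes}
Fix $0<\eta<1$. Let $2g+2=2^\nu m$, where $\nu\ge1$, $m$ is odd and $\ord_m(2)\ge m^\eta$. Then for all but a proportion $O_\eta\big(\exp(-m^{\eta/3})\big)$ of $P\in\cP_{2g+2}$ we have
\[
\delta(P)\ge\Big(1-2^{-\nu}+O_\eta\big(m^{-\eta/3}\big)\Big)g .
\]
\end{theorem}

\begin{remark}
The hypothesis holds with $\eta=\frac12$ for almost all odd $m$, by Lemma \ref{orders}, and also for every power of $3$. When $\nu$ and $m$ both tend to infinity, for example along $2g+2=6^k$, it follows that $100\%$ of the zeros of $100\%$ of the $L(s,\chi_P)$ are linearly independent.
\end{remark}

Let $N_k(P)$ be the number of $\F_{q^k}$-points on the smooth projective curve $y^2=P(x)$. LI would imply that $N_k(P)$ comes arbitrarily close to Weil's upper bound, on the scale $q^{k/2}$. We obtain this asymptotically in $g$, even when $\nu=1$.

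\begin{corollary}\label{maximal}
Under the hypotheses of Theorem \ref{primes}, and outside an exceptional set of the same size,
\[
\limsup_{k\to\infty}\frac{N_k(P)-q^k-1}{q^{k/2}}=2g\Big(1+O_\eta\big(m^{-\eta/3}\big)\Big).
\]
\end{corollary}

\section{Preliminaries}\label{prelim}

\subsection{Quadratic Dirichlet $L$-functions over function fields}

We refer to \cite{rosen} for the facts in this subsection. We have $|\cH_n|=q^{n-1}(q-1)$ for $n\ge2$, and
\begin{equation}\label{ppt}
\frac{q^d}{d}\ll|\cP_d|\le\frac{q^d}{d},\qquad|\cP_d|=\frac{q^d}{d}\Big(1+O\big(q^{-d/2}\big)\Big).
\end{equation}
For monic $D$ and $f$, let $\chi_D(f)=\big(\frac Df\big)$ be the Jacobi symbol. It is multiplicative in both $D$ and $f$, and quadratic reciprocity states that
\begin{equation}\label{recip}
\chi_D(f)=(-1)^{\frac{q-1}{2}d(D)d(f)}\chi_f(D).
\end{equation}
In the variable $u=q^{-s}$, the $L$-function of $\chi_D$ is
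\[
\cL(u,\chi_D)=\prod_{Q}\big(1-\chi_D(Q)u^{d(Q)}\big)^{-1},
\qquad\text{while}\qquad\prod_Q\big(1-u^{d(Q)}\big)^{-1}=\frac1{1-qu}.
\]
For $D\in\cH_n$ it is a polynomial with integer coefficients, and by Weil's theorem
\begin{equation}\label{zeros}
\cL(u,\chi_D)=(1-u)^{n-2g-1}\prod_{j=1}^{2g}\Big(1-uq^{1/2}\exp(-2\pi i\theta_{j,D})\Big)
\end{equation}
with real $\theta_{j,D}$. These may be numbered so that $\theta_{j+g,D}=-\theta_{j,D}$. The curve $y^2=D(x)$ has
\begin{equation}\label{count}
N_k(D)=q^k+1-q^{k/2}\sum_{j=1}^{2g}\exp(2\pi ik\theta_{j,D})
\end{equation}
points over $\F_{q^k}$.

Let $\cK$ be the completion of the maximal unramified extension of $\Q_2$. Its ring of integers $\cO$ has residue field $\overline{\F}_2$. We normalise the valuation on $\overline{\cK}$ by $v(2)=1$, and put $I=\mathrm{Gal}(\overline{\cK}/\cK)$. We fix an embedding of $\overline{\Q}\subset\mathbb{C}$ in $\overline{\cK}$, so that $I$ permutes the zeros of $\cL(u,\chi_D)$.

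\subsection{Preliminary lemmas}

\begin{lemma}[The Weil bound]\label{weil}
If $V$ is monic and not a square, then
\[
\frac1{|\cP_d|}\sum_{P\in\cP_d}\chi_V(P)\ll d(V)q^{-d/2}.
\]
\end{lemma}
\begin{proof}
Combine \cite[(2.5)]{rudnick}, which is also \cite[Lemma 3.6]{BF}, with \eqref{ppt}.
\end{proof}

\begin{lemma}\label{divisible}
Let $f$ be monic and square-free, and let $\rho(f)$ be the proportion of $D\in\cH_n$ divisible by $f$. Then $\rho(f)\le\frac{3}{2}|f|^{-1}$. If $d(f)\le n-2$, then
\[
\frac1{|f|}\Big(1-\frac32\sum_{P|f}\frac1{|P|}\Big)\le\rho(f)\le\frac1{|f|}.
\]
\end{lemma}
\begin{proof}
The first bound holds since $|\cH_n|\ge\frac23q^n$. The multiples of $f$ in $\cH_n$ correspond to the elements of $\cH_{n-d(f)}$ coprime to $f$, and $|\cH_{n-d(f)}|=|\cH_n|/|f|$. Now apply the first bound in $\cH_{n-d(f)}$ to each $P|f$.
\end{proof}

For $\zeta\in\overline{\F}_2^{\times}$ we put
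\[
\F_\zeta=\F_2(\zeta+\zeta^{-1}),\qquad k(\zeta)=[\F_\zeta:\F_2].
\]
If $k=k(\zeta)$ then $\zeta^{2^k}=\zeta^{\pm1}$, so the order of $\zeta$ divides $4^k-1$. We write $\mu_m$ for the group of $m$-th roots of unity in $\overline{\F}_2$.

\begin{lemma}\label{orders}
\begin{enumerate}
\item For all but $o(n)$ integers $d\le n$ we have $\ord_{m(d)}(2)\ge d^{1/2}$.
\item For $m$ odd and $T\ge1$, all but $O_\varepsilon(m^{1+\varepsilon}/T)$ elements $\zeta\in\mu_m$ satisfy $k(\zeta)\ge\ord_m(2)/2T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part is contained in Theorem 1 of Kurlberg and Pomerance \cite{KP}. For the second, let $\zeta$ have order $t$. The kernel of $(\Z/m\Z)^\times\to(\Z/t\Z)^\times$ has at most $m/t$ elements, so $2k(\zeta)\ge\ord_t(2)\ge\ord_m(2)t/m$. By the divisor bound, only $O_\varepsilon(m^{1+\varepsilon}/T)$ elements of $\mu_m$ have $t<m/T$.
\end{proof}

The next lemma describes the local extensions that will occur. Extensions of this kind are classical (see \cite{amano} for prime degree), and we prove what we need.

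\begin{lemma}\label{local}
Let $e\ge2$ be a power of $2$, and let
\[
\Psi(y)=y^e+2\big(a_{e-1}y^{e-1}+\dots+a_1y+a_0\big),\qquad a_i\in\cO.
\]
Let $a,b\in\overline{\F}_2$ be the residues of $a_0,a_1$. Suppose that $a\ne0$ and $b\notin\F_2$.
\begin{enumerate}
\item The group $I$ acts doubly transitively on the $e$ roots of $\Psi$.
\item The splitting field of $\Psi$ over $\cK$ determines $e$ and $j=a^{e-1}/b^e$.
\item If $y\ne y'$ are roots of $\Psi$, then $(1+y')/(1+y)$ is not a root of unity.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The polynomial $\Psi$ is Eisenstein. So if $y$ is a root and $E=\cK(y)$, then $[E:\cK]=e$, $v(y)=1/e$, and the ring of integers of $E$ is $\cO[y]$. Since $\binom ei$ is even for $0<i<e$, we have
\[
\frac{\Psi(y+z)}{z}=z^{e-1}+2\sum_{i=0}^{e-2}c_iz^i,\qquad c_i\in\cO[y],
\]
and $c_0=\Psi'(y)/2$ has residue $b\ne0$. Hence
\begin{equation}\label{gap}
v(y'-y)=\frac1{e-1}
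\end{equation}
for every other root $y'$. As $\frac1{e-1}$ has order $e-1$ modulo $\frac1e\Z$, the polynomial $\Psi(y+z)/z$ is irreducible over $E$. This proves (1).

(2) Choose $\varpi$ with $\varpi^{e-1}=2$ and put $z=\varpi w$. After division by $2$ the polynomial above reduces to $w^{e-1}+b$, which is separable. By Hensel's lemma it splits over $E(\varpi)$. Thus the Galois group of $\Psi$ has order exactly $e(e-1)$, which determines $e$. This group is solvable, so by Hall's theorem its subgroups of order $e-1$ are conjugate. Therefore the splitting field determines $E$ up to $\cK$-isomorphism.

Let $\pi$ be any uniformiser of $E$, with minimal polynomial $\Psi_\pi$. We claim that
\begin{equation}\label{invariant}
2\,N_{E/\cK}(\pi)^{e-1}\big/\Psi_\pi'(\pi)^e
\end{equation}
is a unit with residue $j$. This will show that $j$ depends only on $E$. For $\pi=y$ the claim holds because $N_{E/\cK}(y)=2a_0$ and $\Psi'(y)=2c_0$. In general $\pi=f(y)$, where $f\in\cO[y]$ has $f(0)\in2\cO$ and $c=f'(0)\in\cO^\times$. The quotients $\pi/y$ and $(f(y)-f(y'))/(y-y')$ have the same residue as $c$. So, on residues, replacing $y$ by $\pi$ multiplies the norm by $c^e$ and the derivative by $c^{e-1}$. These factors cancel in \eqref{invariant}.

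(3) A root of unity $\xi\ne1$ with $v(\xi-1)>0$ has order $2^i$ for some $i\geq1$, and then $v(\xi-1)=2^{1-i}$. By \eqref{gap}, the quotient in (3) can be a root of unity only if $e=2$ and the quotient is $-1$. In that case $-2a_1=y+y'=-2$, so $b=1$, contrary to our assumption.
\end{proof}

\section{Computing the $L$-function modulo $4$}\label{modfour}

\subsection{The factorisation}

For $P\in\cP_d$ and $0<i<d$, define $s_i(P)\in\{0,1\}$ and $S_P\in\Z[u]$ by
\[
\chi_P\big(x^{q^i}-x\big)=(-1)^{s_i(P)},\qquad S_P(u)=\sum_{0<i<d}s_i(P)u^i .
\]
Up to a sign, these symbols are the quadratic characters of the differences of the roots of $P$. They resemble the spins of prime ideals introduced in \cite{FIMR}. The following lemma refines a well-known congruence modulo $2$; see \cite[Proposition 2.4]{costa}.

\begin{lemma}\label{factor}
For $D\in\cH_n$ there are signs $\epsilon_P=\pm1$, depending on $D$ and $P$, such that
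\[
(1-qu)\cL(u,\chi_D)\equiv\prod_{P|D}\Big(1+\epsilon_Pu^{d(P)}+2S_P(u)\Big)\pmod 4 .
\]
\end{lemma}
\begin{proof}
We work in $\Z[[u]]$. Put $w_Q=u^{d(Q)}/(1-u^{d(Q)})$, so that
\[
\big(1+u^{d(Q)}\big)^{-1}\equiv\big(1-u^{d(Q)}\big)^{-1}(1+2w_Q)\pmod4 .
\]
Let $[P,Q]$ be $1$ if $\chi_P(Q)=-1$, and $0$ otherwise. Comparing the Euler product of $\cL$ with that of $(1-qu)^{-1}$ gives
\begin{equation}\label{euler}
(1-qu)\cL(u,\chi_D)\equiv\Big(1+2\sum_{P|D}\sum_{Q\nmid D}[P,Q]w_Q\Big)\prod_{P|D}\big(1-u^{d(P)}\big)\pmod 4 .
\end{equation}

Fix $P|D$, of degree $d$. Let $V_i$ be the product of the primes $Q\ne P$ whose degree divides $i$. The coefficient of $u^i$ in $\sum_Q[P,Q]w_Q$, where now $Q$ runs over all primes, is odd exactly when $\chi_P(V_i)=-1$. We claim that $\chi_P(V_i)$ depends only on $i$ modulo $d$. By \eqref{recip}, it is enough to prove this for the parity of $d(V_i)$ and for the class of $V_i$ modulo $P$. If $d\nmid i$, then $V_i=x^{q^i}-x$ and both statements are clear. If $d|i$, then $PV_i=x^{q^i}-x$. So $d(V_i)\equiv d+1\pmod2$, and differentiating gives $P'V_i\equiv-1\pmod P$. This proves the claim.

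It follows that $\sum_Q[P,Q]w_Q$ is congruent modulo $2$ to $S_P(u)/(1-u^d)$ plus an integer multiple of $w_P$. The terms with $Q|D$, which are absent from \eqref{euler}, are integer multiples of $w_Q$. Hence there are integers $c_P$ such that the double sum in \eqref{euler} is congruent modulo $2$ to
\[
\sum_{P|D}\frac{S_P(u)+c_Pu^{d(P)}}{1-u^{d(P)}} .
\]
Since $1+2\sum f_P\equiv\prod(1+2f_P)\pmod4$ for any $f_P\in\Z[[u]]$, the lemma follows with $\epsilon_P\equiv2c_P-1\pmod4$.
\end{proof}

\subsection{The clusters of zeros}

From now on $P$ has even degree $d=em$, where $m$ is odd and $e\ge2$ is a power of $2$. By \eqref{recip}, $\chi_P(V)=\chi_V(P)$ for all monic $V$. Also $-1$ is a square modulo $P$, and $(x^{q^{d-i}}-x)^{q^i}\equiv x-x^{q^i}\pmod P$. Therefore
\begin{equation}\label{symmetry}
s_{d-i}(P)=s_i(P).
\end{equation}
For $\zeta\in\mu_m$, define two elements of $\F_\zeta$ by
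\[
A_P(\zeta)=\sum_{0<i<d/2}s_i(P)(\zeta^i+\zeta^{-i}),\qquad B_P(\zeta)=\sum_{\substack{0<i<d/2\\ i\text{ odd}}}s_i(P)(\zeta^i+\zeta^{-i}).
\]
Let $\widetilde\zeta\in\cO$ be the $m$-th root of unity lifting $\zeta$. The \emph{cluster} of $D$ at $\zeta$ consists of the zeros $u$ of $\cL(u,\chi_D)$ with $v(u-\widetilde\zeta)>0$.

\begin{lemma}\label{cluster}
Let $P|D$ have even degree $d=em$. There are $c_1,c_2\in\F_2$, depending only on $D$ and $P$, with the following property. Suppose that $1\ne\zeta\in\mu_m$, and that $\zeta^{d(Q)}\ne1$ for every other prime $Q|D$. Then the cluster at $\zeta$ consists of the numbers $\widetilde\zeta(1+y)$, where $y$ runs over the roots of a polynomial
\[
\Psi(y)=y^e+2\big(a_{e-1}y^{e-1}+\dots+a_1y+a_0\big),\qquad a_i\in\cO,
\]
and the residues of $a_0$ and $a_1$ are
\begin{equation}\label{ab}
a=A_P(\zeta)+c_1,\qquad b=B_P(\zeta)+c_2 .
\end{equation}
\end{lemma}
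\begin{proof}
Put $u=\widetilde\zeta(1+y)$ in Lemma \ref{factor}. By our assumptions on $\zeta$, the factor $1-qu$ and the factors belonging to the primes $Q\ne P$ become units of $\cO[[y]]$. Thus $\cL(u,\chi_D)$ is a unit times a series
\[
G(y)\equiv1+\epsilon_P(1+y)^d+2S_P\big(\widetilde\zeta(1+y)\big)\pmod4 .
\]
Modulo $2$ we have $G\equiv1+(1+y^e)^m\equiv y^e+O(y^{2e})$. By the Weierstrass preparation theorem, $G=U\Psi$, where $\Psi$ has the stated shape and $U$ is a unit with $U\equiv1\pmod{(2,y^2)}$. Comparing the first two coefficients, we find that $2a_0\equiv G(0)$ and $2a_1\equiv G'(0)\pmod4$. Hence
\[
a=\frac{1+\epsilon_P}{2}+S_P(\zeta),\qquad b=\frac d2+\zeta S_P'(\zeta).
\]
Now pair the terms $i$ and $d-i$ by means of \eqref{symmetry}. The middle term $i=d/2$ contributes a constant in $\F_2$ to each expression, because $\zeta^{d/2}=1$.
\end{proof}

\subsection{The distribution of $A_P$ and $B_P$}

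Both $A_P(\zeta)$ and $B_P(\zeta)$ are $\F_2$-linear functions of the vector
\[
\mathbf{s}(P)=\big(s_i(P)\big)_{0<i<d/2}\in\F_2^{d/2-1}.
\]

\begin{lemma}\label{onto}
Let $\zeta,\zeta'\in\mu_m\setminus\{1\}$. The linear map $\mathbf{s}\mapsto\big(A(\zeta),B(\zeta)\big)$ from $\F_2^{d/2-1}$ to $\F_\zeta^2$ is onto. If $\zeta+\zeta^{-1}$ and $\zeta'+\zeta'^{-1}$ are not conjugate over $\F_2$, then the map
\[
\mathbf{s}\mapsto\big(A(\zeta),B(\zeta),A(\zeta'),B(\zeta')\big)\in\F_\zeta^2\times\F_{\zeta'}^2
\]
is also onto.
\end{lemma}
\begin{proof}
Put $\tau=\zeta+\zeta^{-1}$, which is non-zero. Then $\zeta^i+\zeta^{-i}=T_i(\tau)$, where $T_i\in\F_2[X]$ is monic of degree $i$, has no constant term, and involves only exponents congruent to $i$ modulo $2$. Since $d/2\ge m$, all indices $1\le i\le m-1$ are available. So for any $f_1,f_2\in\F_2[X]$ of degree less than $(m-1)/2$, there is a vector $\mathbf{s}$ such that
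\[
B(\zeta)=\tau f_1(\tau^2),\qquad A(\zeta)+B(\zeta)=\tau^2f_2(\tau^2)
\]
for all $\zeta\in\mu_m$. The element $\tau^2$ generates $\F_\zeta$. As $\zeta$ varies over $\mu_m\setminus\{1\}$, it runs over a Galois-stable set of size $(m-1)/2$. Both claims now follow from the Chinese Remainder Theorem.
\end{proof}

The Weil bound gives little information about $s_i(P)$ when $i$ is close to $d/2$, so we do not prove that these linear images are equidistributed. It will be enough to know that they avoid small sets.

\begin{lemma}\label{small}
Let $d$ be even and let $\lambda:\F_2^{d/2-1}\to X$ be a linear map onto a space of dimension $h\geq1$. If $\cE\subset X$ and $|\cE|\ll2^{3h/4}$, then the proportion of $P\in\cP_d$ with $\lambda(\mathbf{s}(P))\in\cE$ is $O(2^{-h/200})$.
\end{lemma}
\begin{proof}
Let $t=\lceil0.24h\rceil$, so that $t\le h\le d/2-1$. Let $Y$ be the quotient of $X$ by the span of the images of the last $t$ basis vectors. Then $|Y|\ge2^{h-t}$. For $z\in Y$, let $p(z)$ be the proportion of $P\in\cP_d$ for which $\lambda(\mathbf{s}(P))$ maps to $z$.

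A non-trivial character of $Y$, evaluated at the image of $\mathbf{s}(P)$, has the form
\[
\prod_{i\in J}(-1)^{s_i(P)}=\chi_V(P),\qquad V=\prod_{i\in J}\big(x^{q^i}-x\big),
\]
where $J$ is a non-empty set of integers in $[1,d/2-1-t]$. The polynomial $V$ is not a square, since each prime of degree $\max J$ divides it exactly once. Also $d(V)\le q^{d/2-t}$. By Lemma \ref{weil} the mean value of the character is $O(q^{-t})=O(3^{-t})$. Parseval's identity now gives
\[
\sum_{z\in Y}p(z)^2\ll2^{t-h}+9^{-t}\ll2^{-0.76h},
\]
because $0.24\log_29=0.7607\ldots>0.76$. By the Cauchy--Schwarz inequality, the sum of $p(z)$ over the image of $\cE$ is $\ll(2^{0.75h-0.76h})^{1/2}=2^{-h/200}$.
\end{proof}

\section{Counting the independent zeros}\label{rank}

Here we prove Theorems \ref{main}, \ref{joint} and \ref{primes}.

\subsection{Separating the clusters}\label{separate}

The \emph{type} of a square-free polynomial is the multiset of the degrees of its prime factors. Fix $r$ types, and let $D_1,\dots,D_r$ be independent and uniformly distributed among the monic, square-free polynomials of these types. Fix also a real number $\kappa\ge2$. We call a triple $\alpha=(i,d,\zeta)$ \emph{admissible} if
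\begin{itemize}
\item $d$ is even and is the degree of a prime factor $P$ of $D_i$;
\item $\zeta\in\mu_{m(d)}$, and $\zeta^{d(Q)}\ne1$ for every other prime factor $Q$ of $D_i$;
\item $k(\zeta)\ge\kappa$.
\end{itemize}
These conditions depend only on the types. The third implies that $\zeta\ne1$. The second implies that $P$ is the only prime factor of $D_i$ of degree $d$, and we denote it by $P_{i,d}$. It follows that the primes $P_{i,d}$ which occur in admissible triples are independent, and that each is uniformly distributed in $\cP_d$.

With $\alpha$, the triple $\overline\alpha=(i,d,\zeta^{-1})$ is also admissible, and $\overline\alpha\neq\alpha$. Write $e_\alpha=d/m(d)$. Let $Z_\alpha$ be the cluster of $D_i$ at $\zeta$, and let $a_\alpha,b_\alpha\in\F_\zeta$ be given by \eqref{ab}. When $b_\alpha\ne0$, put
\[
j_\alpha=a_\alpha^{e_\alpha-1}\big/b_\alpha^{e_\alpha}.
\]
We say that $(D_1,\dots,D_r)$ is \emph{separated} if the following hold for all admissible $\alpha$ and $\beta$:
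\begin{enumerate}
\item[(S1)] $a_\alpha\ne0$, $b_\alpha\notin\F_2$, and $j_\alpha$ generates $\F_\zeta$ over $\F_2$;
\item[(S2)] if $e_\alpha=e_\beta$ and $j_\alpha=j_\beta$, then $\beta=\alpha$ or $\beta=\overline\alpha$.
\end{enumerate}

\begin{proposition}\label{generic}
If there are $N$ admissible triples, then $(D_1,\dots,D_r)$ is separated with probability $1-O(N^22^{-\kappa/100})$.
\end{proposition}
\begin{proof}
We use two observations throughout. First, $a_\alpha\neq0$ and $j_\alpha$ together determine $b_\alpha$, since $e_\alpha$ is a power of $2$. Second, the pair $(c_1,c_2)$ in \eqref{ab} has only four possible values. We allow all of them when forming the sets $\cE$ below, which affects only the implied constants.

Let $\alpha=(i,d,\zeta)$, $P=P_{i,d}$ and $k=k(\zeta)$. The proper subfields of $\F_\zeta$ contain $O(2^{k/2})$ elements in all. So if (S1) fails for $\alpha$, then $(A_P(\zeta),B_P(\zeta))$ lies in a fixed set $\cE\subset\F_\zeta^2$ of size $O(2^{3k/2})$. By Lemmas \ref{onto} and \ref{small}, with $h=2k$, this has probability $O(2^{-k/100})$.

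Now let $\beta=(i',d',\zeta')$ be different from $\alpha$ and $\overline\alpha$, with $e_\beta=e_\alpha$. We bound the probability that (S1) holds for both triples and $j_\alpha=j_\beta$. This event is empty unless $\F_{\zeta'}=\F_\zeta$, which we therefore assume. Put $\tau=\zeta+\zeta^{-1}$ and $\tau'=\zeta'+\zeta'^{-1}$. There are three cases.

\emph{Case 1: $(i',d')\ne(i,d)$.} Condition on $P_{i',d'}$. Then $j_\beta$ has at most four possible values, so $(A_P(\zeta),B_P(\zeta))$ is confined to a set of size $O(2^k)$. Since $P$ is still uniform in $\cP_d$, the probability is $O(2^{-k/100})$ as before.

\emph{Case 2: $(i',d')=(i,d)$, and $\tau'$ is not conjugate to $\tau$.} The equation $j_\alpha=j_\beta$ confines $(A_P(\zeta),B_P(\zeta),A_P(\zeta'),B_P(\zeta'))$ to a subset of $\F_\zeta^4$ of size $O(2^{3k})$. By Lemmas \ref{onto} and \ref{small}, with $h=4k$, the probability is $O(2^{-k/50})$.

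\emph{Case 3: $(i',d')=(i,d)$, and $\tau'$ is conjugate to $\tau$.} Since $\zeta'\ne\zeta^{\pm1}$, we have $\tau'=\tau^{2^t}$ with $0<t<k$, that is, $\zeta'=\zeta^{\pm2^t}$. The constants $c_1,c_2$ are the same for $\alpha$ and $\beta$, so \eqref{ab} gives $j_\beta=j_\alpha^{2^t}$. By (S1) this differs from $j_\alpha$, and the event is empty.

Summing over $\alpha$ and $\beta$ completes the proof.
\end{proof}

\subsection{The action of inertia}

\begin{proposition}\label{independent}
If $(D_1,\dots,D_r)$ is separated, then
\[
\delta(D_1,\dots,D_r)\ge\frac12\sum_{\alpha\ \mathrm{admissible}}(e_\alpha-1).
\]
\end{proposition}
\begin{proof}
By (S1), Lemma \ref{local} applies to the polynomial $\Psi$ of each admissible cluster. Let
\[
W_\alpha=\Big\{\sum_{u\in Z_\alpha}r_u[u]\ :\ r_u\in\Q,\ \sum_{u\in Z_\alpha} r_u=0\Big\},
\]
a space of formal linear combinations. This is a representation of $I$ of dimension $e_\alpha-1$. Since $I$ fixes $\widetilde\zeta$, it acts doubly transitively on $Z_\alpha$, so $W_\alpha$ is irreducible and non-trivial. The kernel of this representation is the subgroup of $I$ fixing the splitting field of $\Psi$. Hence, by Lemma \ref{local}(2) and (S2),
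\begin{equation}\label{noniso}
W_\alpha\not\simeq W_\beta\qquad\text{for }\beta\ne\alpha,\overline\alpha .
\end{equation}

Let $\mathcal{A}$ contain one triple from each pair $\{\alpha,\overline\alpha\}$, and consider the $I$-equivariant linear map
\[
\varphi:\bigoplus_{\alpha\in\mathcal{A}}W_\alpha\longrightarrow\overline{\cK}^{\times}\otimes_\Z\Q,\qquad\sum r_u[u]\longmapsto\sum u\otimes r_u .
\]
By \eqref{noniso}, every subrepresentation of the left side is the sum of some of the $W_\alpha$. By Lemma \ref{local}(3), the kernel of $\varphi$ contains none of them. So $\varphi$ is injective.

The image of $\varphi$ is spanned by quotients $u/u'$ of two zeros in the same cluster. The trivial zero $u=1$ lies in no admissible cluster, so each of these quotients is an algebraic number of the form $\exp\big(2\pi i(\theta_{j,D}-\theta_{j',D})\big)$, with $D$ one of $D_1,\dots,D_r$. We have shown that they generate a multiplicative group of rank $\sum_{\alpha\in\mathcal A}(e_\alpha-1)$. Equivalently, the differences $\theta_{j,D}-\theta_{j',D}$ span a subspace of $\mathbb{R}/\Q$ of this dimension.
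\end{proof}

\subsection{Counting the admissible triples}

For a single $D\in\cH_n$, let $\Delta_\kappa(D)$ be the lower bound in Proposition \ref{independent}. If we counted every $\zeta\in\mu_{m(d)}$, admissible or not, then a prime factor of degree $d=em$ would contribute $m(e-1)/2=(d-m)/2$, and the total would be $\Delta(D)$. So $\Delta_\kappa(D)\le\Delta(D)$. To bound the difference, let $\sigma_\kappa(m)$ be the proportion of $\zeta\in\mu_m$ with $k(\zeta)<\kappa$.

\begin{lemma}\label{loss}
We have
\[
\big\langle\Delta(D)-\Delta_\kappa(D)\big\rangle_{\cH_n}\ll(\log n)^4+\sum_{d\le n}\sigma_\kappa\big(m(d)\big).
\]
\end{lemma}
\begin{proof}
Let $P|D$ have degree $d=em$. Each inadmissible $\zeta\in\mu_m$ loses less than $e$. There are $m\sigma_\kappa(m)$ elements with $k(\zeta)<\kappa$, and another prime factor of $D$, of degree $d'$, excludes $\gcd(m,m(d'))$ elements. By Lemma \ref{divisible} and \eqref{ppt}, the mean loss is
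\[
\ll\sum_{d\le n}\sigma_\kappa\big(m(d)\big)+\sum_{d,d'\le n}\frac{\gcd(m(d),m(d'))}{m(d)\,d'} .
\]
After summing over the powers of $2$ in $d$ and $d'$, the second sum is
\[
\ll\log n\sum_{m,m'\le n}\frac{\gcd(m,m')}{mm'}\ll(\log n)^4. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $r=1$ and $\kappa=400\log_2n$. There are at most $n$ admissible triples. So by Propositions \ref{generic} and \ref{independent}, applied to each type in turn, we have $\delta(D)\ge\Delta_\kappa(D)$ for all but a proportion $O(n^{-2})$ of $D\in\cH_n$. The exceptions contribute $O(1/n)$ to the mean value in the theorem.

It remains to bound the sum in Lemma \ref{loss}. Let $\mathcal{T}$ be the set of positive integers that divide $4^k-1$ for some $1\le k<\kappa$. Since $4^\kappa=n^{800}$, the divisor bound gives $|\mathcal{T}|\ll_\varepsilon n^{\varepsilon/2}$. If $k(\zeta)<\kappa$, then the order of $\zeta$ lies in $\mathcal{T}$. Therefore
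\[
\sum_{d\le n}\sigma_\kappa\big(m(d)\big)\ll\log n\sum_{t\in\mathcal{T}}\ \sum_{\substack{m\le n\\ t|m}}\frac tm\ll|\mathcal{T}|(\log n)^2\ll_\varepsilon n^\varepsilon ,
\]
and the theorem follows.

\subsection{Proof of Theorem \ref{joint}}

We first record the mean value of $\Delta$. By Lemma \ref{divisible} and \eqref{ppt}, the mean number of prime factors of $D$ of degree $d$ is $(1+O(q^{-d/2}))/d$ if $d\le n-2$, and is $O(1/n)$ if $d=n-1$ or $n$. There are $n/2^{\nu+1}+O(1)$ integers $d\le n$ with $d/m(d)=2^\nu$. Hence
\begin{equation}\label{mean}
\begin{split}
\big\langle\Delta(D)\big\rangle_{\cH_n}&=\frac12\sum_{d\le n}\Big(1-\frac{m(d)}d\Big)+O(1)\\
&=\frac n2\Big(1-\sum_{\nu\ge0}2^{-2\nu-1}\Big)+O(1)=\frac g3+O(1).
\end{split}
\end{equation}

Now take $\kappa=n^{1/2-\varepsilon/2}$. Whatever the types of $D_1,\dots,D_r$, there are at most $rn$ admissible triples, and $(rn)^22^{-\kappa/100}=o(1)$ in our range of $r$. By Propositions \ref{generic} and \ref{independent}, the mean value of $\delta(D_1,\dots,D_r)$ is at least $(1-o(1))\,r\langle\Delta_\kappa(D)\rangle_{\cH_n}$.

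By Lemma \ref{orders}(1), all but $o(n)$ integers $d\le n$ have $\ord_{m(d)}(2)\ge n^{1/2}/\log n$. For these $d$, Lemma \ref{orders}(2) with $T=n^{\varepsilon/4}$ shows that $\sigma_\kappa(m(d))\ll_\varepsilon n^{-\varepsilon/8}$. So Lemma \ref{loss} and \eqref{mean} give $\langle\Delta_\kappa(D)\rangle_{\cH_n}=g/3+o(g)$, as required.

\subsection{Proof of Theorem \ref{primes}}\label{proofprimes}

We may assume that $m$ is large in terms of $\eta$. Take $r=1$, the type consisting of the single degree $2g+2$, and $\kappa=\frac12m^{\eta/2}$. By Lemma \ref{orders}(2) with $T=m^{\eta/2}$, all but $O_\eta(m^{1-\eta/3})$ elements of $\mu_m$ give admissible triples. By Proposition \ref{generic}, $P$ is separated apart from a proportion
\[
\ll m^22^{-\kappa/100}\ll_\eta\exp\big(-m^{\eta/3}\big)
\]
of exceptions. If $P$ is separated, then Proposition \ref{independent} gives
\[
\delta(P)\ge\frac{2^\nu-1}{2}\Big(m+O_\eta\big(m^{1-\eta/3}\big)\Big)=\Big(1-2^{-\nu}+O_\eta\big(m^{-\eta/3}\big)\Big)(g+1),
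\]
which proves the theorem.

\section{Proof of Corollaries \ref{third} and \ref{distribution}}\label{cors}

Corollary \ref{third} follows at once from Theorem \ref{main} and \eqref{mean}.

For Corollary \ref{distribution} we may assume that $\varepsilon$ is small. By Theorem \ref{main} and Markov's inequality, $\delta(D)\ge\Delta(D)-\varepsilon g/2$ for all but a proportion $o(1)$ of $D\in\cH_n$. So it suffices to study $\Delta(D)$.

Let $X(D)$ be the number of prime factors of $D$ whose degree is even and lies in $[8\varepsilon g,n/3]$. A prime factor of even degree $d$ contributes at least $d/4$ to $\Delta(D)$. Thus $X(D)\ge1$ implies $\Delta(D)\ge2\varepsilon g$. By Lemma \ref{divisible} and \eqref{ppt},
\[
M:=\langle X\rangle_{\cH_n}=\tfrac12\log(1/\varepsilon)+O(1),\qquad\big\langle X(X-1)\big\rangle_{\cH_n}\le M^2+o(1)
\]
as $g\to\infty$. The variance of $X$ is therefore at most $M+o(1)$. By Chebyshev's inequality, $X(D)=0$ for a proportion at most $1/M+o(1)$ of $D$. This proves the first statement.

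For the second, choose a power of two $e$ with $4/\varepsilon\le e<8/\varepsilon$. Suppose that $D$ has a prime factor whose degree is a multiple of $e$ and lies in $[(1-\varepsilon/4)n,n-2]$. Then
\[
\Delta(D)\ge(1-\varepsilon/4)^2\,\frac n2\ge(1-\varepsilon/2)g .
\]
No $D$ has two such factors. So by Lemma \ref{divisible} and \eqref{ppt}, the proportion of $D$ that have one is at least $\varepsilon/(4e)+o(1)\ge\varepsilon^2/32+o(1)$.

\section{Proof of Corollary \ref{maximal}}\label{points}

The upper bound $2g$ is clear from \eqref{count}. For the lower bound, let $P$ be separated, with $\kappa$ as in Section \ref{proofprimes}, and put $e=2^\nu$. Let $\mathcal{Z}$ be the set of distinct zeros of $\cL(u,\chi_P)$ other than $u=1$, and write $u=q^{-1/2}\exp(2\pi i\theta_u)$ for $u\in\mathcal Z$. The zeros in admissible clusters are simple. The number $B$ of the remaining non-trivial zeros, counted with multiplicity, satisfies $B\ll_\eta gm^{-\eta/3}$. The involution $u\mapsto\overline u=1/(qu)$ commutes with $I$ and maps $Z_\alpha$ onto $Z_{\overline\alpha}$.

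Consider the space of relations
\[
R=\Big\{r\in\Q^{\mathcal{Z}}\ :\ \sum_ur_u\theta_u\in\Q\Big\}.
\]
It is stable under $I$, because it is the kernel of the map $r\mapsto\sum_u(qu^2)\otimes r_u$ to $\overline{\cK}^\times\otimes\Q$.

Call an admissible $\alpha$ \emph{free} if $W_\alpha$ does not occur in the permutation representation of $I$ on the remaining zeros. By \eqref{noniso}, at most $B/(e-1)$ pairs $\{\alpha,\overline\alpha\}$ fail to be free. Their clusters contain at most $2eB/(e-1)\le4B$ zeros. So all but at most $5B$ of the $2g$ zeros lie in free clusters.

Let $\alpha$ be free. The $W_\alpha$-isotypic component of $\Q^{\mathcal{Z}}$ is then $W_\alpha\oplus W_{\overline\alpha}$. Its intersection with $R$ contains the diagonal copy of $W_\alpha$ defined by $r_u=r_{\overline u}$. It does not contain $W_\alpha$, by Lemma \ref{local}(3), so it equals that diagonal. Since $R$ is the direct sum of its isotypic components, it follows that for every $r\in R$ the difference $r_u-r_{\overline u}$ is independent of $u\in Z_\alpha$. If $r$ has integer entries, then
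\[
\sum_{u\in Z_\alpha\cup Z_{\overline\alpha}}r_u\equiv\sum_{u\in Z_\alpha}(r_u-r_{\overline u})\equiv0\pmod2,
\]
because $|Z_\alpha|=e$ is even.

Define $t_u=\frac12$ if $u$ lies in a free cluster, and $t_u=0$ otherwise. We have shown that $\sum r_ut_u\in\Z$ whenever $r\in\Z^{\mathcal{Z}}$ and $\sum r_u\theta_u\in\Z$. By Kronecker's theorem, $(t_u)_u$ is a limit point of the sequence $(k\theta_u)_u$ in $(\mathbb{R}/\Z)^{\mathcal{Z}}$ as $k\to\infty$. Now \eqref{count} gives
\[
\limsup_{k\to\infty}\frac{N_k(P)-q^k-1}{q^{k/2}}\ge2g-10B,
\]
and the corollary follows.

\begin{thebibliography}{99}

\bibitem{amano} S. Amano, \emph{Eisenstein equations of degree $p$ in a $\mathfrak p$-adic field}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{18} (1971), 1--21.

\bibitem{BDKL} A. Bailleul, L. Devin, D. Keliher and W. Li, \emph{Exceptional biases in counting primes over function fields}, arXiv:2302.13665.

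\bibitem{BF} H. M. Bui and A. Florea, \emph{Zeros of quadratic Dirichlet $L$-functions in the hyperelliptic ensemble}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8013--8045.

\bibitem{cha} B. Cha, \emph{Chebyshev's bias in function fields}, Compos. Math. \textbf{144} (2008), 1351--1374.

\bibitem{chavdarov} N. Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. \textbf{87} (1997), 151--180.

\bibitem{global} \emph{Chowla's nonvanishing conjecture over global function fields of odd characteristic}, preprint, arXiv:2612.34089.

\bibitem{costa} E. Costa, R. Donepudi, R. Fernando, V. Karemaker, C. Springer and M. West, \emph{Restrictions on Weil polynomials of Jacobians of hyperelliptic curves}, arXiv:2002.02067.

\bibitem{DKZ} T. Dupuy, K. S. Kedlaya and D. Zureick-Brown, \emph{Angle ranks of abelian varieties}, arXiv:2112.02455.

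\bibitem{ELS} J. S. Ellenberg, W. Li and M. Shusterman, \emph{Nonvanishing of hyperelliptic zeta functions over finite fields}, Algebra Number Theory \textbf{14} (2020), 1895--1909.

\bibitem{FIMR} J. B. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.

\bibitem{girstmair} K. Girstmair, \emph{Linear relations between roots of polynomials}, Acta Arith. \textbf{89} (1999), 53--96.

\bibitem{humphries} P. Humphries, \emph{On the Mertens conjecture for function fields}, Int. J. Number Theory \textbf{10} (2014), 341--361.

\bibitem{ingham} A. E. Ingham, \emph{On two conjectures in the theory of numbers}, Amer. J. Math. \textbf{64} (1942), 313--319.

\bibitem{kowalski} E. Kowalski, \emph{The large sieve, monodromy, and zeta functions of algebraic curves, II: independence of the zeros}, Int. Math. Res. Not. (2008); arXiv:0807.2118.

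\bibitem{KPS} P. Koymans, C. Pagano and M. Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, arXiv:2609.11855.

\bibitem{KP} P. Kurlberg and C. Pomerance, \emph{On the periods of the linear congruential and power generators}, Acta Arith. \textbf{119} (2005), 149--169.

\bibitem{li} W. Li, \emph{Vanishing of hyperelliptic $L$-functions at the central point}, J. Number Theory \textbf{191} (2018), 85--103.

\bibitem{rosen} M. Rosen, \emph{Number theory in function fields}, Graduate Texts in Mathematics \textbf{210}, Springer, 2002.

\bibitem{RS} M. Rubinstein and P. Sarnak, \emph{Chebyshev's bias}, Experiment. Math. \textbf{3} (1994), 173--197.

\bibitem{rudnick} Z. Rudnick, \emph{Traces of high powers of the Frobenius class in the hyperelliptic ensemble}, Acta Arith. \textbf{143} (2010), 81--99.

\bibitem{wang} V. Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.

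\end{thebibliography}

\end{document}
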